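\documentclass[12pt,a4paper]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\pr}{pr}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cX}{\mathcal{X}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title{The Generalised Fermat Equation $x^2+y^3=z^n$ for Large $n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Assuming the weak Bombieri--Lang conjecture, of which a proof has recently
  been announced, we solve $x^2+y^3=z^n$ in coprime integers for all
  sufficiently large~$n$. Every solution with $xyz \neq 0$ comes from
  $3^2-2^3=1$. The main step is to deduce the Frey--Mazur conjecture from
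  that of Bombieri and Lang. Unconditionally, we solve $qx^2+y^3=z^{15}$
  for all but finitely many primes $q \equiv 5 \bmod 12$.
\end{abstract}

\maketitle

\section{Introduction}

Fix non-zero integers $\alpha$, $\beta$, $\gamma$ and exponents $k,l,n \ge 2$,
and consider the generalised Fermat equation
\begin{equation}\label{eqn:gen}
  \alpha x^k+\beta y^l=\gamma z^n .
\end{equation}
We call an integer solution \emph{primitive} when $\gcd(x,y,z)=1$, and
\emph{trivial} when $xyz=0$. If $1/k+1/l+1/n<1$, then there are only finitely
many primitive solutions, by a theorem of Darmon and Granville~\cite{DG}.
It is expected that the three terms still take only finitely many values
when the exponents are allowed to vary in this range.

For $\alpha=\beta=\gamma=1$, most of the known non-trivial primitive solutions
have $2$ and~$3$ among their exponents. Much work has therefore gone into
\begin{equation}\label{eqn:main}
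  x^2+y^3=z^n .
\end{equation}
This equation was solved for $n=7$ in~\cite{PSS}, for $n=8$ and~$9$
in~\cite{Br8,Br9}, for $n=10$ in~\cite{Brown,Siksek}, and for $n=15$ by
Siksek and Stoll~\cite{SS}. Bennett, Chen, Dahmen and Yazdani~\cite{BCDY}
treat $n=3p$ for primes $p \equiv 1 \bmod 8$. The case $n=11$ is settled
in~\cite{FNS} under the Generalised Riemann Hypothesis, and $n=25$ is reduced
in~\cite{FS} to five explicit equations. As far as we are aware, no prime
exponent $n \ge 13$ has been resolved.

In this note we treat all large exponents at once. Our input is the
\emph{weak Bombieri--Lang conjecture}:
\begin{itemize}
  \item[(BL)] \emph{If $W$ is a geometrically integral variety of general type
  and of positive dimension over a number field~$K$, then $W(K)$ is not
  Zariski dense in~$W$.}
\end{itemize}
Here a variety is of general type if a smooth projective birational model of it
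is. A proof of the strong Bombieri--Lang conjecture, which implies~(BL), has
been announced by OpenAI, as reported in \cite[footnote~1]{LH}. We have not
checked that proof, so we list~(BL) as a hypothesis wherever it is used.
If the announced proof is correct, then all our results are unconditional.

\begin{thm}\label{thm:main}
  Assume \textup{(BL)}. There is a constant $n_0$ such that, for $n \ge n_0$,
  every primitive solution of~\eqref{eqn:main} has $(x,y,z^n)$ equal to one of
  \[ (\pm 1,-1,0), \quad (\pm 1,0,1), \quad (0,1,1), \quad (0,-1,-1), \quad
     (\pm 3,-2,1). \]
  More generally, for any non-zero integers $\alpha$, $\beta$, $\gamma$,
  the equation
  \begin{equation}\label{eqn:coeff}
    \alpha x^2+\beta y^3=\gamma z^n, \qquad
    \gcd(x,y,z)=1, \quad |z|>1, \quad n \ge 7
  \end{equation}
  has only finitely many integer solutions $(x,y,z,n)$.
\end{thm}

The constant $n_0$ is not effective. The theorem thus gives the expected
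finiteness for the whole family $(2,3,n)$, but it does not settle any
particular exponent, such as $13$ or~$25$.

Two other conjectures are well known to imply the conclusion of
Theorem~\ref{thm:main}. One is the $abc$ conjecture (see~\cite{DG,FNS}).
The other is the Frey--Mazur conjecture, which removes the obstruction that the
known solutions present to the modular method. We take the second route, and
our main task is to prove the following.

\begin{thm}\label{thm:FM}
  Assume \textup{(BL)}, and let $K$ be a number field. There is a constant
  $p_K$ with the following property. If $p>p_K$ is prime and $E$, $E'$ are
  elliptic curves over~$K$ with $E[p] \cong E'[p]$ as Galois modules, then
  $E$ and~$E'$ are isogenous over~$K$.
\end{thm}

Applying (BL) to the surface that parametrises such pairs $(E,E')$ gives
information for only one $p$ at a time. Instead we turn a single non-isogenous
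pair into many principally polarised abelian fourfolds, by gluing $E^2$
to~$E'^2$. Their number grows linearly with~$p$, and they all give rational
points on one twist of a Siegel modular variety that does not depend on~$p$.
Under~(BL), the number of points on such a twist is bounded.

The closest earlier work is that of \c{T}urca\c{s}~\cite{Turcas}, who deduces
Serre's uniformity conjecture from~(BL). The idea of gluing along the
$p$-torsion in many inequivalent ways is taken from there, where it is applied
to $E \times E$ and the gluings come from a non-split Cartan subgroup.
In our situation $E[p]$ typically has only scalar automorphisms. We obtain the
gluings by squaring both curves and using a matrix, as in Zarhin's trick.

Finally, we extend the case $n=15$ unconditionally in a different direction,
to an infinite family of twists.

\begin{thm}\label{thm:twist}
  Let $m \ge 5$. For all but finitely many primes $q \equiv 5 \bmod 12$,
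  every primitive solution of
  \begin{equation}\label{eqn:twist}
    q x^2+y^3=z^{3m}
  \end{equation}
  is trivial.
\end{thm}

Theorems \ref{thm:main} and~\ref{thm:FM} are proved in
Sections~\ref{sec:frey}--\ref{sec:torsion}, and Theorem~\ref{thm:twist} in
Section~\ref{sec:twist}. Only Sections \ref{sec:fibres} and~\ref{sec:torsion}
use~(BL).

\section{Reduction to Congruences between Elliptic Curves}\label{sec:frey}

The arguments in this section are standard. We need the following form of the
theorem of Darmon and Granville \cite[Theorem 2]{DG}.

\begin{thm}\label{thm:DG}
  For fixed non-zero integers $\alpha$, $\beta$, $\gamma$ and fixed exponents
  with $1/k+1/l+1/n<1$, equation~\eqref{eqn:gen} has only finitely many
  primitive solutions.
\end{thm}

Let $S$ be the set of primes dividing $6\alpha\beta\gamma$, and put
$N_S=\prod_{\ell \in S} \ell^8$. To a solution of~\eqref{eqn:coeff} we attach
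the Frey curve
\[ E \colon Y^2 = X^3+3\alpha\beta y X-2\alpha^2\beta x , \]
which is the curve of \cite{PSS,FNS} adapted to the coefficients. It has
$c_4=-144\alpha\beta y$ and $\Delta=-1728\alpha^3\beta^2\gamma z^n$, so that
\begin{equation}\label{eqn:j}
  j(E)=\frac{1728\,\beta y^3}{\gamma z^n}
      =1728-\frac{1728\,\alpha x^2}{\gamma z^n} .
\end{equation}
A prime $\ell \notin S$ cannot divide both $y$ and~$z$. Hence $E$ is minimal
and semistable at~$\ell$, and $n \mid \ord_\ell(\Delta)$.

Suppose first that $n$ has a prime divisor $p>163$ with $p \notin S$.
Then $E[p]$ is irreducible by~\cite{Mazur}. By modularity~\cite{BCDT} and level
lowering~\cite{Ribet}, it arises from a newform~$f$ of weight~$2$, trivial
character and level dividing~$N_S$. There are only finitely many such~$f$.
For each prime $\ell \notin S \cup \{p\}$, the coefficient $a_\ell(f)$ is
congruent modulo a prime above~$p$ to $a_\ell(E)$ or to $\pm(\ell+1)$,
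according to whether $E$ has good or multiplicative reduction at~$\ell$.

If $f$ does not have rational coefficients, fix a prime $\ell \notin S$,
depending only on~$f$, with $a_\ell(f) \notin \Q$. Then $p$ divides the norm of
the non-zero algebraic integer
\[ \ell \prod_{a=-\ell-1}^{\ell+1} \bigl(a_\ell(f)-a\bigr) , \]
and so $p$ is bounded. For larger~$p$, the form $f$ therefore corresponds to an
elliptic curve $E'/\Q$ of conductor dividing~$N_S$, and $E[p] \cong E'[p]$.

Next we show that $E$ and~$E'$ are not isogenous when $p$ is large.
Let $\delta$ be the denominator of~$j(E)$, and let $\ell$ be a prime
dividing~$z$. Since $\ell$ does not divide both $x$ and~$y$, one of the two
expressions in~\eqref{eqn:j} shows that $\ell^n \mid 1728\alpha\beta\delta$.
If $E$ is isogenous to~$E'$, then it is one of the finitely many elliptic curves
of conductor dividing~$N_S$. In that case $\delta$ is bounded, and hence so
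are $n$ and~$p$.

It remains to consider exponents $n$ whose prime divisors are all at most some
given bound~$P$. Let $m$ be the least divisor of~$n$ with $m \ge 7$.
Then $m \le 6P$, and $(x,y,z^{n/m})$ is a primitive solution of
$\alpha x^2+\beta y^3=\gamma w^m$. By Theorem~\ref{thm:DG}, $|z|^{n/m}$ is
bounded. As $|z| \ge 2$, this bounds~$n$. We record the outcome.

\begin{prop}\label{prop:frey}
  Fix $\alpha$, $\beta$, $\gamma$ and a bound $P$. If \eqref{eqn:coeff} has
  solutions with $n$ arbitrarily large, then there are a prime $p>P$ and
  elliptic curves $E$, $E'$ over~$\Q$, not isogenous over~$\Q$, such that
  $E[p] \cong E'[p]$ as Galois modules.
\end{prop}

\section{Gluing $E^2$ to $E'^2$}\label{sec:glue}

Let $E$, $E'$ be elliptic curves over a number field~$K$ that are not isogenous
over~$K$. Let $p$ be an odd prime, and let $\phi \colon E[p] \to E'[p]$ be an
isomorphism of Galois modules. We write the Weil pairings additively.
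There is then some $d \in \F_p^\times$ such that
$\langle \phi P,\phi Q\rangle=d\langle P,Q\rangle$ for all $P,Q \in E[p]$.
The set
\[ \Sigma=\{(a,b) \in \F_p^2 : d(a^2+b^2)=-1\} \]
has $p \pm 1$ elements. For $\sigma=(a,b) \in \Sigma$, define an isomorphism of
Galois modules $\phi_\sigma \colon E^2[p] \to E'^2[p]$ by
\[ \phi_\sigma(P_1,P_2)=(a\phi P_1-b\phi P_2,\; b\phi P_1+a\phi P_2) . \]

Put $A=E^2 \times E'^2$, with the product principal polarisation~$\lambda$,
and let $\Gamma_\sigma \subset A[p]$ be the graph of~$\phi_\sigma$.
Distinct elements of~$\Sigma$ give distinct graphs. For $P=(P_1,P_2)$ and
$Q=(Q_1,Q_2)$ in $E^2[p]$, the terms involving $ab$ cancel, and we find
\[ \langle \phi_\sigma P,\phi_\sigma Q\rangle
   = d(a^2+b^2)\bigl(\langle P_1,Q_1\rangle+\langle P_2,Q_2\rangle\bigr)
   = -\langle P,Q\rangle . \]
Thus $\Gamma_\sigma$ is a Galois stable isotropic subgroup of order~$p^4$ in
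$A[p]=\ker(p\lambda)$. Let
\[ \pi_\sigma \colon A \to A_\sigma=A/\Gamma_\sigma \]
be the quotient map. By \cite[Proposition 16.8]{Milne}, there is a polarisation
$\lambda_\sigma$ on~$A_\sigma$ with $\pi_\sigma^*\lambda_\sigma=p\lambda$.
It is unique, and hence defined over~$K$. It is principal, because
$\deg(p\lambda)=p^8=(\deg \pi_\sigma)^2$. For every $N$ prime to~$p$, the map
$\pi_\sigma$ induces an isomorphism of Galois modules $A[N] \cong A_\sigma[N]$.

We now bound the number of coincidences among the pairs
$(A_\sigma,\lambda_\sigma)$. Suppose that
$h \colon (A_\sigma,\lambda_\sigma) \to (A_\tau,\lambda_\tau)$ is an isomorphism
over~$K$. The graphs meet the factors $E^2$ and~$E'^2$ of~$A$ trivially, so
$\pi_\sigma$ and~$\pi_\tau$ restrict to embeddings of each factor.
The quotient $A_\tau/\pi_\tau(E^2)$ is isogenous to~$E'^2$, so it receives no
non-zero $K$-homomorphism from~$E^2$. It follows that $h$ maps
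$\pi_\sigma(E^2)$ onto~$\pi_\tau(E^2)$, and likewise for~$E'^2$. Therefore
\[ h \circ \pi_\sigma=\pi_\tau \circ (u \times u') \]
for certain automorphisms $u$ of~$E^2$ and $u'$ of~$E'^2$. Comparing kernels
gives
\begin{equation}\label{eqn:graphs}
  \Gamma_\tau=(u \times u')(\Gamma_\sigma) .
\end{equation}
Pulling back~$\lambda_\tau$ shows that $u \times u'$ preserves~$p\lambda$, and
hence~$\lambda$.

Write $u$ as a $2 \times 2$ matrix over~$\End(E)$. Since $u$ preserves the
product polarisation, the degrees of the entries in each column add up to~$1$.
So $u$ is a monomial matrix whose non-zero entries are automorphisms of~$E$.
This leaves at most $2 \cdot 6^2=72$ possibilities for~$u$, and the same holds
for~$u'$. By~\eqref{eqn:graphs}, there are at most $72^2$ possibilities
for~$\tau$ once $\sigma$ is given. This proves the following.

\begin{prop}\label{prop:glue}
  Let $p$ be an odd prime. Suppose that two elliptic curves over~$K$ have
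  isomorphic $p$-torsion modules but are not isogenous over~$K$. Then there are
  at least $(p-1)/72^2$ principally polarised abelian fourfolds over~$K$,
  pairwise non-isomorphic over~$K$, whose $N$-torsion modules are isomorphic to
  each other for every $N$ prime to~$p$.
\end{prop}

\section{Rational Points in Fibres}\label{sec:fibres}

We say that a complex quasi-projective scheme is \emph{geometrically mordellic}
if all its integral locally closed subvarieties of positive dimension are of
general type. Under~(BL), the number of rational points is bounded in any family
of such schemes. This is due to Abramovich and Voloch~\cite{AV}, who extended
the argument of Caporaso, Harris and Mazur~\cite{CHM} for curves. As our
families are not proper, we give the proof in the form that we need.
It rests on Abramovich's fibred power theorem~\cite{Abramovich}.

\begin{thm}\label{thm:power}
  Let $V \to B$ be a smooth surjective morphism of integral complex varieties
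  whose fibres are integral, of positive dimension and of general type.
  Then for some $r \ge 1$, the $r$-fold fibred power of $V$ over~$B$ admits a
  dominant rational map to a variety~$W$ of general type and of positive
  dimension.
\end{thm}

The conclusion is birational in nature, so we may always pass to a smooth
projective model of the family over an open subset of~$B$. If the family is
defined over a number field~$K$, then by spreading out and specialising we may
take $W$ and the rational map to be defined over a finite extension of~$K$.
In that case (BL) implies that the $K$-points of the fibred power are not
Zariski dense.

Now assume~(BL). Let $\cX \to B_0$ be a morphism of quasi-projective
$K$-schemes whose fibres over the complex points of~$B_0$ are geometrically
mordellic and of dimension at most~$e$. We show by induction on~$e$ that
$\#\cX_b(K)$ is bounded for $b \in B_0(K)$. If $e=0$, then the morphism is
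quasi-finite and the claim is clear.

Let $e>0$. We may take $\cX$ to be reduced and non-empty. By Noetherian
induction on~$\cX$, it is enough to prove the claim for the restriction of the
family to some non-empty open subset~$V$ of~$\cX$, which we choose to be
integral. Let $B$ be a variety whose function field is the algebraic closure
in~$K(V)$ of the function field of the closure of the image of~$V$.
After shrinking $V$ and~$B$, we obtain a factorisation
\[ V \to B \to B_0 \]
in which $B$ is smooth, $B \to B_0$ is quasi-finite, and $V \to B$ is smooth and
surjective with geometrically integral fibres. The fibres of $B \to B_0$ have
bounded size, so it suffices to treat $V \to B$. By induction, we may suppose
that its fibres have dimension~$e$. We may also suppose that $B$ has a
$K$-point, in which case $B$ is geometrically integral.

Write $V^i$ for the $i$-fold fibred power of $V$ over~$B$, with $V^0=B$, and let
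$\pr_i \colon V^i \to V^{i-1}$ be the map that forgets the last coordinate.
By Theorem~\ref{thm:power} and~(BL), there is some $r$ for which the Zariski
closure $Z_r$ of~$V^r(K)$ is a proper subset of~$V^r$. For $i=r,\ldots,1$,
define
\[ Z_{i-1}=V^{i-1} \setminus \pr_i(V^i \setminus Z_i) . \]
The maps $\pr_i$ are smooth and hence open, so each $Z_i$ is a proper closed
subset of~$V^i$. Consider the $r$ families
\begin{equation}\label{eqn:smaller}
  Z_i \setminus \pr_i^{-1}(Z_{i-1}) \longrightarrow V^{i-1} \setminus Z_{i-1} ,
  \qquad 1 \le i \le r .
\end{equation}
Their complex fibres are proper closed subsets of complex fibres of $V \to B$.
These fibres are thus geometrically mordellic and of dimension less than~$e$.
By induction, there is a common bound~$c$ for the number of $K$-points in the
fibres of the families~\eqref{eqn:smaller}.

Let $b$ be a $K$-point of $B \setminus Z_0$, and let $i$ be minimal such that
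$V_b(K)^i \subseteq Z_i$. Then $1 \le i \le r$, and by minimality there is a
point $w \in V_b(K)^{i-1}$ outside~$Z_{i-1}$. (For $i=1$ this means $w=b$.)
The set $\{w\} \times V_b(K)$ lies in the fibre of~\eqref{eqn:smaller}
above~$w$, so $\#V_b(K) \le c$. The claim therefore holds on the preimage of
$B \setminus Z_0$ in~$V$, which is open and non-empty. This finishes the
induction, and we have the following.

\begin{prop}\label{prop:fibres}
  Assume \textup{(BL)}. Let $\cX \to B$ be a morphism of quasi-projective
  schemes over a number field~$K$ whose complex fibres are geometrically
  mordellic. Then $\#\cX_b(K)$ is bounded as $b$ runs through~$B(K)$.
\end{prop}

\section{Abelian Varieties with Prescribed Torsion}\label{sec:torsion}

Let $\mathbb{H}_g$ be the Siegel upper half space, and let $\Gamma(N)$ be the
principal congruence subgroup of level~$N$ in $\mathrm{Sp}_{2g}(\Z)$.
We use the following theorem of Brunebarbe~\cite{Brunebarbe}.

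\begin{thm}\label{thm:Bru}
  For every $g \ge 1$ there is an $N \ge 3$ such that every subvariety of
  $\Gamma(N) \backslash \mathbb{H}_g$ is of general type.
\end{thm}

Fix $g$ and such an~$N$. Let $\cA$ be the moduli scheme over~$K$ of triples
$(A,\lambda,\iota)$, where $(A,\lambda)$ is a principally polarised abelian
variety of dimension~$g$ and $\iota \colon (\Z/N\Z)^{2g} \to A[N]$ is an
isomorphism, with no condition on the Weil pairing. This scheme is
quasi-projective \cite[Chapter 7]{GIT}. Each connected component of~$\cA_\C$ is
isomorphic to $\Gamma(N) \backslash \mathbb{H}_g$, so $\cA_\C$ is geometrically
mordellic. The finite group $G=\GL_{2g}(\Z/N\Z)$ acts on~$\cA$ on the right by
composition with~$\iota$.

We collect the twists of $\cA$ into a single family. In the affine space with
coordinates $(v_\rho)_{\rho \in G}$, let $U$ be the open subset where the
coordinates are pairwise distinct. The group $G$ acts freely on~$U$ by
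$(v \cdot \eta)_\rho=v_{\eta\rho}$. Put
\[ \cX=(\cA \times U)/G, \qquad B=U/G . \]
Every complex fibre of $\cX \to B$ is isomorphic to~$\cA_\C$. Assuming~(BL),
Proposition~\ref{prop:fibres} gives a constant~$\kappa$ such that
$\#\cX_b(K) \le \kappa$ for all $b \in B(K)$.

Let $M$ be a $\Gal(\overline{K}/K)$-module that is free of rank~$2g$
over~$\Z/N\Z$. The group isomorphisms $t \colon (\Z/N\Z)^{2g} \to M$ are the
geometric points of a finite \'etale $K$-scheme~$T$, which is a right
$G$-torsor. As $K$ is infinite, there is a function $\theta$ on~$T$, defined
over~$K$, that separates these points. The map
\[ v \colon T \to U, \qquad v(t)=\bigl(\theta(t\rho)\bigr)_{\rho \in G} \]
is $G$-equivariant and defined over~$K$. Its image is a Galois stable $G$-orbit,
which defines a point $b \in B(K)$ depending only on $M$ and~$\theta$.

Suppose that $(A,\lambda)$ is defined over~$K$ and that $\psi \colon M \to A[N]$
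is an isomorphism of Galois modules. The points
\[ \bigl((A,\lambda,\psi \circ t),\, v(t)\bigr), \qquad t \in T(\overline{K}), \]
form a Galois stable $G$-orbit in $\cA \times U$, and so define a point
of~$\cX_b(K)$. Suppose that $(A',\lambda',\psi')$ defines the same point.
Since $v$ is injective, there is an isomorphism
$h \colon (A,\lambda) \to (A',\lambda')$ over~$\overline{K}$ with
$h \circ \psi=\psi'$. Every Galois conjugate of~$h$ has the same property.
But an automorphism of a polarised abelian variety that fixes the $N$-torsion
pointwise is trivial when $N \ge 3$ \cite[Proposition 17.5]{Milne}.
Hence $h$ is defined over~$K$. We conclude as follows.

\begin{prop}\label{prop:torsion}
  Assume \textup{(BL)}. For every $g \ge 1$ and every number field~$K$, there
  are integers $N \ge 3$ and $\kappa$ with the following property. For each
  Galois module~$M$, there are at most $\kappa$ isomorphism classes over~$K$ of
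  principally polarised abelian varieties $A/K$ of dimension~$g$ with
  $A[N] \cong M$.
\end{prop}

Take $g=4$, and let $p>\max\{N,\,72^2\kappa+1\}$ be prime. If two non-isogenous
elliptic curves over~$K$ had isomorphic $p$-torsion, then
Proposition~\ref{prop:glue} would contradict Proposition~\ref{prop:torsion}.
This proves Theorem~\ref{thm:FM}.

By Theorem~\ref{thm:FM} and Proposition~\ref{prop:frey} with $P=p_\Q$, the
exponent~$n$ in~\eqref{eqn:coeff} is bounded. Each of the remaining exponents
contributes finitely many solutions, by Theorem~\ref{thm:DG}. In particular,
for large~$n$ a primitive solution of~\eqref{eqn:main} has $z^n \in \{0,1,-1\}$.
If $z=0$, then coprimality gives $(x,y)=(\pm 1,-1)$. It is classical that the
integral points on $x^2+y^3=1$ are $(\pm 1,0)$, $(0,1)$ and $(\pm 3,-2)$, and
that the only one on $x^2+y^3=-1$ is $(0,-1)$. Theorem~\ref{thm:main} follows.

\section{The Equation $qx^2+y^3=z^{3m}$}\label{sec:twist}

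We no longer assume~(BL). The idea is to descend from~\eqref{eqn:twist} to a
finite set of equations in which $q$ does not appear.

Let $q \equiv 5 \bmod 12$ be prime, and let $(x,y,z)$ be a non-trivial primitive
solution of~\eqref{eqn:twist}. Put $Y=-y$ and $Z=z^m$, so that
\[ (Y+Z)(Y^2-YZ+Z^2)=qx^2 . \]
A common prime divisor of $Y$ and~$Z$ would also divide~$x$, so $Y$ and~$Z$ are
coprime. The two factors on the left are positive, and their greatest common
divisor is $1$ or~$3$. The second factor is not divisible by~$9$. Nor is it
divisible by~$q$, since $q \equiv 2 \bmod 3$. Hence there are non-zero integers
$a$, $b$ such that either
\begin{equation}\label{eqn:first}
  Y+Z=qa^2, \qquad Y^2-YZ+Z^2=b^2 ,
\end{equation}
or
\begin{equation}\label{eqn:second}
  Y+Z=3qa^2, \qquad Y^2-YZ+Z^2=3b^2 .
\end{equation}
From \eqref{eqn:first} we would get $b^2 \equiv 3Z^2 \not\equiv 0 \bmod q$.
This is impossible, as $3$ is not a square modulo~$q$.

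So \eqref{eqn:second} holds. Put $F=2b+(Y-Z)$ and $F'=2b-(Y-Z)$. The identity
$4(Y^2-YZ+Z^2)=(Y+Z)^2+3(Y-Z)^2$ gives the first of the relations
\begin{equation}\label{eqn:FF}
  FF'=3q^2a^4, \qquad 4Z=6qa^2-F+F' ,
\end{equation}
and the second follows from the definitions. A prime $\ell \ge 5$ dividing both
$F$ and~$F'$ would divide $Y-Z$ and~$Y+Z$, so there is no such prime.
Replacing $b$ by~$-b$ replaces $(F,F')$ by $(-F',-F)$, so we may suppose that
$q \nmid F$. Then $\ord_\ell(F)$ is divisible by~$4$ for every prime
$\ell \ge 5$, and we can write
\[ F=ct^4 \qquad \text{with integers $c \mid 6^3$ and $t \neq 0$.} \]
Since $t^4$ divides $3(qa^2)^2$, we have $qa^2=st^2$ for some integer~$s$, and
then $cF'=3s^2$. Multiplying the second relation in~\eqref{eqn:FF} by~$c$ and
setting $w=s+ct^2$, we arrive at
\begin{equation}\label{eqn:24m}
  3w^2-4c^2t^4=4cz^m .
\end{equation}
Here $\gcd(t,z)=1$, because $t$ divides $Y+Z$. We have proved the following.

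\begin{prop}\label{prop:twist}
  Let $q \equiv 5 \bmod 12$ be prime, and let $(x,y,z)$ be a non-trivial
  primitive solution of~\eqref{eqn:twist}. Then there are an integer
  $c \mid 6^3$ and a primitive solution $(w,t,z)$ of~\eqref{eqn:24m} such that
  \[ y=z^m-3t^2(w-ct^2) . \]
\end{prop}

For $m \ge 5$ we have $1/2+1/4+1/m<1$, so Theorem~\ref{thm:DG} applies to each
of the finitely many equations~\eqref{eqn:24m}. The pair $(y,z)$ therefore lies
in a finite set that does not depend on~$q$. As $q$ divides the non-zero integer
$z^{3m}-y^3$, only finitely many primes~$q$ can occur. This proves
Theorem~\ref{thm:twist}.

\end{document}
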